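\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{break}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\qed}{\hspace*{\fill}\rule{2mm}{2mm}\par\medskip}
\newcommand{\C}{\mathbb{C}} \newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\disk}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}} \newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}} \newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}} \newcommand{\X}{\mathcal{X}}
\newcommand{\ray}{\mathcal{R}} \newcommand{\strip}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}} \newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\overline\partial}
\title{Quasi-Conformal Homeomorphisms of\\ the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
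\begin{document}
\maketitle

\begin{abstract}
\noindent Every wake at a Misiurewicz point of the Mandelbrot set $\M$ carries a family of first return mappings. We show that a $K$-quasi-conformal matching of the return domains, given for a single pair of parameters, induces a $K$-quasi-conformal mapping between the wakes that respects $\M$. The constant is sharp. It follows that Jung's surgery homeomorphisms extend to quasi-conformal homeomorphisms of the plane.

\noindent A matching need not be composed of finitely many iterates. This freedom yields quasi-conformal homeomorphisms of $\M$ that send any finite set of real primitive hyperbolic components to any other set of the same size. As a consequence, Jung's homeomorphisms do not generate a dense subgroup of the homeomorphism group. Local connectivity of $\M$ is not assumed.
\end{abstract}

\section{Introduction}\label{s1}
Let $f_c(z)=z^2+c$. The points with bounded orbit form the filled Julia set $\K_c$, and the parameters with $c\in\K_c$ form the Mandelbrot set $\M$. Surgery relates different parts of $\M$ by modifying $f_c$ and conjugating the result to a new polynomial $f_d$, cf.~\cite{bd,bf1,bf2}. Each conjugation is quasi-conformal, but this says little about the regularity of the mapping $c\mapsto d$ at $\partial\M$.

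Jung \cite[Thm.~1.1]{ju} obtained homeomorphisms $h:\E_M\to\E_M$, where $\E_M$ is the part of $\M$ in a strip $\strip_M$ bounded by four parameter rays. His surgery changes $f_c$ on two dynamic strips, using compositions of $\pm f_c^{\pm1}$. He showed that $h$ is analytic in the interior of $\M$ and H\"older continuous at Misiurewicz points, and that it has an extension to $\strip_M$ which is quasi-conformal outside of $\M$. He asked two questions:
\begin{itemize}
\item Is $h$ quasi-conformal across $\partial\M$ as well \cite[Sect.~3.4]{ju}?
\item Do these homeomorphisms generate a dense subgroup in the groups of non-trivial homeomorphisms of $\M$ \cite[Sect.~5]{ju}?
\end{itemize}
We shall answer the first with yes and the second with no. Concerning the first, Jung mentions work in progress by Branner and Lyubich; I know of no published proof.

The closest earlier results deal with little copies of $\M$. Lyubich \cite{ly1} proved that the straightening of a primitive copy is quasi-conformal, and Lomonaco and Petersen \cite{lp1,lp2} compared satellite copies. These theorems do not match the decorations attached to the copies. The homeomorphisms between limbs in \cite{bf2} do respect all of $\M$, but they are shown there to be quasi-conformal only in the exterior. Those of Dudko and Schleicher \cite{ds} do not extend to neighborhoods. By a theorem of Luo \cite{luo}, $\partial\M$ has no non-trivial local conformal symmetry.

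Both answers come from a more general construction. Suppose that two parameter rays with strictly preperiodic angles land together. The part $\Lambda$ of the open sector between them where the potential is less than $1$ will be called a \emph{truncated wake}. For $c\in\Lambda$, the dynamic rays with the same angles define an analogous domain $P_c\ni c$. The first return mapping $R_c$ to $P_c$ is defined on countably many \emph{return domains}, and it maps each of them onto $P_c$ with degree $2$. Their complement $X_c$ in $\overline{P_c}$ moves holomorphically: for a base point $c_*\in\Lambda$, the Boettcher coordinates provide homeomorphisms $\iota_c:X_{c_*}\to X_c$. See Sect.~\ref{s31} for details. A tilde refers to a second wake, which may be equal to the first.

\begin{dfn}[Matching]\label{Dm}
A \emph{matching} is a homeomorphism $\eta:X_{c_*}\to\tilde X_{\tilde c_*}$ that extends to a quasi-conformal homeomorphism $P_{c_*}\to\tilde P_{\tilde c_*}$ and satisfies $\tilde R_{\tilde c_*}\circ\eta=\eta\circ R_{c_*}$ on the boundary of every return domain. The essential supremum of its dilatation on $X_{c_*}$ is denoted by $K(\eta)$.
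\end{dfn}

Nothing is assumed about the critical orbits of the two base points.

\begin{thm}[Construction and Quasi-Conformality of $h$]\label{Th}
Let $\eta$ be a matching for the truncated wakes $\Lambda$ and $\tilde\Lambda$.

$1.$ For each $c\in\Lambda$ there is a unique $d=h(c)\in\tilde\Lambda$, such that $\tilde\iota_d\circ\eta\circ\iota_c^{-1}$ extends to a quasi-conformal conjugation $\psi_c:P_c\to\tilde P_d$ from $R_c$ to $\tilde R_d$ with $\dbar\psi_c=0$ a.e.~on $\K_c\cap P_c$.

$2.$ $h:\Lambda\to\tilde\Lambda$ is a quasi-conformal homeomorphism. Its maximal dilatation is equal to $K(\eta)$.

$3.$ $h$ maps $\Lambda\cap\M$ onto $\tilde\Lambda\cap\M$, and it is analytic in the interior of $\M$.

$4.$ Suppose that $\tilde\Lambda=\Lambda$, $\tilde c_*=c_*$, and $\eta=\id$ on $\partial P_{c_*}$. Then $h$, extended by the identity, is a $K(\eta)$-quasi-conformal homeomorphism of $\C$ with $h(\M)=\M$.
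\end{thm}

Denote by $\G_{qc}$ the group of quasi-conformal homeomorphisms of $\C$ that preserve $\M$ and are analytic in its interior.

\begin{thm}[Jung's Homeomorphisms are Quasi-Conformal]\label{Tj}
Every homeomorphism $\E_M\to\E_M$ according to \cite[Thm.~1.1]{ju} is the restriction of an element of $\G_{qc}$ that is the identity outside of $\strip_M$. In particular, it is H\"older continuous on all of $\E_M$, and so is its inverse. Jung's own extension is quasi-conformal in the whole interior of $\strip_M$.
\end{thm}

A \emph{window} will mean a primitive hyperbolic component of period $>1$ that meets the real axis.

\begin{thm}[Transitivity on Windows]\label{Tw}
$1.$ Let $\Omega_1,\dots,\Omega_m$ and $\Omega'_1,\dots,\Omega'_m$ be two lists of distinct windows, both ordered from right to left. There is an $h\in\G_{qc}$ with $h(\Omega_i)=\Omega_i'$ for all $i$.

$2.$ The homeomorphisms of \cite[Thm.~1.1]{ju} do not generate a dense subgroup in any of the groups $\G_a$, $\G_b$, $\G_q$ of \cite[Def.~5.1]{ju}.
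\end{thm}

The proof of Thm.~\ref{Th} realizes $h$ as the holonomy of a family of disjoint holomorphic disks in a complex surface. Applying the $\lambda$-Lemma to hybrid classes is Lyubich's idea \cite{ly1}, families of return mappings over wakes appear in \cite{ly2}, and Jung had suggested looking for a homotopy from $\id$ to $h$. Our return domains accumulate at $\partial P_c$, so we construct the surface in a Teichm\"uller space instead of a space of quadratic-like germs. It is the equalizer of a pullback and a forgetful mapping, like Epstein's deformation spaces \cite{ep}. It is smooth because quadratic differentials are contracted, as in Thurston's theorem \cite{dht}.

Sect.~\ref{s2} lists the results to be used, and Thm.~\ref{Th} is proved in Sect.~\ref{s3}. In Sect.~\ref{s4}, matchings are obtained from mappings of external angles, which gives Thm.~\ref{Tj}. Sect.~\ref{s5} contains the proof of Thm.~\ref{Tw}.

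\section{Background}\label{s2}
\subsection{Rays and Wakes}\label{s21}
Let $G_c$ be the Green function and $\Phi_c$ the Boettcher conjugation of $f_c$. For $x\in\R/\Z$ and $y>0$, denote by $\Psi_c(x,y)$ the point of potential $y$ on the dynamic ray $\ray_c(x)$. It is defined if the ray reaches this potential without meeting a precritical point. The ray is \emph{unbroken} if this holds for all $y$. Its landing point, if any, is $\gamma_c(x)$. The notations $\ray_M$ and $\Psi_M$ refer to the parameter plane, and $c=\Psi_M(x,y)$ is equivalent to $c=\Psi_c(x,y)$. If $c$ is the center of a hyperbolic component, $\Psi_c$ extends continuously to $y=0$. We use the following facts from \cite{ors,mi,sch}.
\begin{itemize}
\item Call a rational ray $\ray_c(\theta)$ \emph{stable}, if it is unbroken and lands at a point whose orbit avoids $0$ and falls on a repelling cycle. This is an open condition, and a stable ray moves holomorphically together with its landing point. The ray is stable unless $c\in\overline{\ray_M(2^n\theta)}$ for some $n\ge1$.
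\item At a center $c$ of period $n>1$, the two angles of the root have period $n$. Their dynamic rays land at a periodic point on the boundary of the Fatou component containing $c$.
\item At a Misiurewicz point $a$, the critical value has the same external angles as the parameter, and it is an endpoint of the Hubbard tree.
\end{itemize}
Let $0<\theta^-<\theta^+<1$ be two angles of a Misiurewicz point $a$, and set $I=(\theta^-,\theta^+)$. The \emph{wake} $\W$ is the open sector bounded by $\ray_M(\theta^\pm)$ that contains the rays with angles in $I$. Dynamic sectors are defined in the same way. For $c=a$, the rest of the Hubbard tree lies on the same side of the two rays as the fixed point $\alpha$, thus outside of the sector. Hence
\begin{equation}\label{nice}
2^n\theta^\pm\notin\overline I\qquad\text{for all }n\ge1 .
\end{equation}

\begin{lem}[Characterization of the Wake]\label{Lw}
We have $c\in\W$, iff the rays $\ray_c(\theta^\pm)$ are unbroken, they land at a common point $z_c$ whose orbit falls on a repelling cycle, and $c$ belongs to the open sector between them.
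\end{lem}

\pf Let $\W'$ be the set of parameters with these properties. By (\ref{nice}), the orbit of $z_c$ avoids the open sector, so the rays are stable and $\W'$ is open. Let $\Gamma$ be the union of the closed parameter rays with angles $2^n\theta^\pm$, $n\ge1$. It is disjoint from $\overline\W$. On a component of $\C\setminus\Gamma$, the two dynamic rays are stable, and they land together either always or never. The critical value meets their closures only for $c\in\partial\W$. So each component of $\C\setminus(\Gamma\cup\partial\W)$ is contained in $\W'$ or disjoint from it. These components are unbounded, and the external angle of a large $c$ excludes all of them except $\W$. Since the rays land together for $c=a$, we do have $\W\subset\W'$. Now $\W\subset\W'\subset\overline\W$, and $\W'$ is open, thus $\W'=\W$. \qed

\subsection{Quasi-Conformal Mappings}\label{s22}
See \cite{lv} for the basic theory. Jordan domains are bounded, and quasi-conformal or proper analytic mappings between them are extended to the closures. $B(A)$ is the open unit ball of $L^\infty(A)$, and $\mu_\phi$ is the Beltrami coefficient of $\phi$. The pullback $\phi^*\nu$ depends holomorphically on $\nu$, and linearly if $\phi$ is analytic. Two quasi-conformal mappings that agree on a set have the same derivatives a.e.~on that set.
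\begin{itemize}
\item \emph{Rickman's Lemma} \cite{ri,dh}: if a homeomorphism of a domain agrees on a relatively closed set with a quasi-conformal mapping of that domain, and is quasi-conformal off this set, then it is quasi-conformal.
\item \emph{Gluing}: given disjoint Jordan domains $D_j$ and $K$-quasi-conformal homeomorphisms $D_j\to D_j$ that are the identity on $\partial D_j$, their common extension by the identity is $K$-quasi-conformal. For finitely many domains this follows from Rickman's Lemma, and in general by passing to the limit.
\item \emph{$\lambda$-Lemma} \cite{mss,br,sl}: a holomorphic motion over a disk extends to a holomorphic motion of $\C$. This consists of quasi-conformal homeomorphisms, whose Beltrami coefficients are holomorphic in the parameter.
\item \emph{Removability}: if $c$ is a center, a homeomorphism of $\C$ that is quasi-conformal off $\partial\K_c$ is quasi-conformal. Indeed, the basin of $\infty$ is a John domain \cite{cg}, and boundaries of John domains are removable \cite{js}.
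\end{itemize}

\subsection{Teichm\"uller Spaces of Disks}\label{s23}
Let $P$ be a Jordan domain and $v\in P$. The space $T(P)$ is the quotient of $B(P)$, where two coefficients are identified if they have solutions $P\to\disk$ agreeing on $\partial P$. For $T(P,v)$, the solutions shall agree at $v$ as well. By Alexander's trick no isotopy condition is needed, so $T(P,v)$ is the Teichm\"uller space of $P\setminus\{v\}$. We need the following facts \cite{gl}.

Both spaces are bounded domains in complex Banach spaces by the Bers embedding. The projections from $B(P)$ are holomorphic with local holomorphic sections, and a quasi-conformal change of the base surface is biholomorphic. Denote by $Q(\cdot)$ the Banach space of integrable holomorphic quadratic differentials. At the class of $\phi:(P,v)\to(P',v')$, the tangent spaces are the duals of $Q(P')$ and $Q(P'\setminus\{v'\})$, respectively, under the pairing $\int\beta q$ with $\beta\in L^\infty(P')$. The derivative of the forgetful mapping $\pi:T(P,v)\to T(P)$ is the adjoint of the inclusion $Q(P')\to Q(P'\setminus\{v'\})$, whose range has codimension $1$.

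Call $X\subset\overline P$ \emph{thick}, if there is an $r>1$ such that every hyperbolic disk of radius $r$ in $P$ contains a hyperbolic disk of radius $1/r$ lying in $X$. This property is preserved by quasi-conformal homeomorphisms. Luecking's theorem \cite{lue} says that a set which fills a fixed proportion of every hyperbolic disk of some fixed radius carries a fixed proportion of the norm of every $q\in Q(P)$. So for thick $X$ there is a $\kappa<1$ with
\begin{equation}\label{lue}
\int_{P\setminus X}|q|\le\kappa\int_P|q|\qquad\text{for all }q\in Q(P).
\end{equation}

\section{Quasi-Conformal Surgery in Families}\label{s3}
\subsection{Return Mappings}\label{s31}
Set $\Lambda=\{c\in\W\,|\,G_c(c)<1\}$. For $c\in\Lambda$, let $P_c$ be the part of the open dynamic sector where $G_c<1$. Both are Jordan domains, and $c\in P_c$. The vertex $z_c$ is strictly preperiodic, so (\ref{nice}) gives
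\begin{equation}\label{nice2}
f_c^n(\partial P_c)\cap\overline{P_c}=\emptyset\qquad\text{for all }n\ge1 .
\end{equation}
Set $R_c(z)=f_c^n(z)$, where $n\ge1$ is minimal with $f_c^n(z)\in P_c$. The components of the domain of $R_c$ in $\C$ are the \emph{entry domains}. By (\ref{nice2}), the \emph{time} $n$ is constant on each entry domain $D$, and $f_c^j(\overline D)$ avoids $\overline{P_c}$ for $0<j<n$. Hence $f_c^{n-1}:D\to f_c^{-1}(P_c)$ is conformal, $D$ is a Jordan domain, and $R_c:D\to P_c$ is proper of degree $2$ with critical value $c$. The closures of the entry domains are disjoint from each other and from $\partial P_c$. The return domains are the entry domains within $P_c$. Denote the complement of all entry domains by $Y_c$, so that $X_c=Y_c\cap\overline{P_c}$ and $f_c(Y_c)\subset Y_c\setminus P_c$.

Likewise, the angles in $I$ that return to $I$ under doubling form open intervals, the \emph{gaps}. A gap $J$ of time $n$ is mapped affinely onto $I$ by $x\mapsto2^nx$. The gaps are dense in $I$, and their closures are disjoint subsets of $I$. So $C=\overline I\setminus\bigcup J$ is a Cantor set. The \emph{box} $\Pi_J=J\times(0,2^{-n})$ is similar to $\Pi=I\times(0,1)$. Let $\X$ be $\overline\Pi$ with all boxes and their bases $J\times\{0\}$ removed. The boundary of a return domain consists of two preimages of $z_c$ and of two arcs, each of which corresponds under $\Psi_c$ to the three upper sides of a box.

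\begin{lem}[Motion and Thickness]\label{Lm}
$1.$ For $c,d\in\Lambda$, the mapping $\Psi_d\circ\Psi_c^{-1}$ extends from $Y_c\setminus\K_c$ to a homeomorphism $\iota_c^d:Y_c\to Y_d$. It conjugates $f_c$ to $f_d$, depends holomorphically on $d$, and has a quasi-conformal extension to $\C$. The set $Y_c\cap\K_c$ has area zero, and $\dbar\iota_c^d=0$ a.e.~on $Y_c$.

$2.$ If $c$ is a center, then $X_c=\Psi_c(\X)$. For every $c\in\Lambda$, a point of $X_c$ belongs to $\K_c$, iff each of its neighborhoods meets infinitely many return domains.

$3.$ $X_c$ is thick in $P_c$.
\end{lem}

\pf 1. Let $\mathcal Y$ be the set of $(x,y)$, $y>0$, with $2^n(x,y)\notin\Pi$ for all $n\ge1$. It is preserved when $y$ is increased. Descending gradient lines of $G_c$ cannot leave $P_c$, so ascending lines cannot leave $Y_c$. All precritical points lie in entry domains. Finally, $\Psi_c(x,y)\in P_c$ iff $(x,y)\in\Pi$, wherever $\Psi_c$ is defined. Together these facts show that $\Psi_c$ is defined on $\mathcal Y$ and maps it bijectively onto $Y_c\setminus\K_c$. Thus this set moves holomorphically over $\Lambda$. Extend the motion to $\C$.

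The boundaries of the entry domains of time $n$ are finitely many disjoint Jordan curves. Their union is the closure of the $\Psi_c$-image of a subset of $\mathcal Y$ that does not depend on $c$. So the motion respects these curves, the entry domains, and $Y_c$. For $c\notin\M$, $\K_c$ is a Cantor set of area zero, while $Y_c\cup\{\infty\}$ is a continuum. Thus $Y_c\cap\K_c$ is a null set, and $Y_c\setminus\K_c$ is dense in $Y_c$. The motion carries both properties to every $c\in\Lambda$. The claims follow, since $\Psi_d\circ\Psi_c^{-1}$ is a conformal conjugation near each point of $Y_c\setminus\K_c$.

2. For a center, density and the continuity of $\Psi_c$ give $X_c=\Psi_c(\X)$ and $X_c\cap\K_c=\gamma_c(C)$. Infinitely many gaps accumulate at each point of $C$, so return domains accumulate at each point of $\gamma_c(C)$. They do not accumulate at escaping points, since $G_c<2^{-n}$ on a domain of time $n$. For other parameters apply item~1.

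3. We omit the index $c$. Let $A$ be the closure of the union of all return domains. By item~2 it meets $\partial P$ only at the vertex $z$. If $l$ is the preperiod of $\theta^\pm$ and $p$ is their period, the local branch $L=f^{-l}\circ f^{l+p}$ has a repelling fixed point at $z$ and preserves both rays. Choose a small linearizing disk $O$ around $z$, such that $f^j(O)\cap P=\emptyset$ for $1\le j\le l+p$. Then a point $u\in O$ belongs to $P$, or to $X$, iff $L^{-1}(u)$ does. So there are compact sets $A_0\subset P$ and $A_1\subset P\cap O$ with
\[ A\setminus\{z\}\subset A_0\cup\bigcup_{n\ge0}L^{-n}(A_1). \]
$A_1$ meets finitely many components of $P\cap O$. Each of these has a boundary point in $\partial P\setminus\{z\}$, so it contains a closed disk $\Delta\subset X$. By the Schwarz Lemma for $L^{-n}:P\cap O\to P$, every point of $L^{-n}(A_1)$ has bounded hyperbolic distance from all points of one of the sets $L^{-n}(\Delta)\subset X$. Such a set contains a Euclidean disk with radius comparable to its distance from $z\in\partial P$, hence a hyperbolic disk of definite radius. The analogous statement for $A_0$ holds by compactness. A point of $P$ is either within distance $1$ of $A$, or it is the center of a hyperbolic unit disk in $X$. \qed

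We write $\iota_c$ for the restriction of $\iota_{c_*}^c$ to $X_{c_*}$.

\subsection{The Space of Marked Systems}\label{s32}
A \emph{system} $S=(P,R)$ consists of a Jordan domain $P$, countably many Jordan domains $D_j$ with disjoint closures in $P$, and proper analytic mappings $R:D_j\to P$ of degree $2$ with a common critical value $v$. Set $X=\overline P\setminus\bigcup D_j$. Matchings $\phi:S\to S'$ are defined as in Def.~\ref{Dm}. The coefficient $\mu_\phi\in B(X)$ does not depend on the extension of $\phi$.

Given a matching $\phi$, choose a quasi-conformal $\phi_0:(P,v)\to(P',v')$ that agrees with $\phi$ on $\partial P$. On each $D_j$ it has two lifts to the corresponding domain $D_j'$, and exactly one of them agrees with $\phi$ on $\partial D_j$. Compare these lifts with a quasi-conformal extension of $\phi$, and apply gluing. We obtain a quasi-conformal \emph{lift} $\phi_1:P\to P'$ with
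\begin{equation}\label{lift}
\phi_1=\phi\ \text{ on }X,\qquad R'\circ\phi_1=\phi_0\circ R,\qquad
\mu_{\phi_1}=\mu_\phi+R^*\mu_{\phi_0}.
\end{equation}
Here the two summands are extended by $0$ from $X$ and from $\bigcup D_j$.

From now on let $S=(P,R)$ be the return system $S_{c_*}=(P_{c_*},R_{c_*})$. A \emph{marked system} is a pair $(S',\phi)$ with a matching $\phi:S\to S'$. Two pairs $(S',\phi')$ and $(S'',\phi'')$ are identified, if $\phi''\circ(\phi')^{-1}$ extends to a conformal conjugation. Denote by $Z(\mu)$ the set of marked systems with $\mu_\phi=\mu$. Define
\[ \Sigma:T(P,v)\times B(X)\to T(P),\qquad \Sigma([\nu],\mu)=[\mu+R^*\nu]. \]
To see that this is well-defined, write another representative of $[\nu]$ as $\omega_0^*\nu$, with $\omega_0=\id$ on $\partial P\cup\{v\}$. The lift $\omega_1$ for the identity matching satisfies $\mu+R^*\omega_0^*\nu=\omega_1^*(\mu+R^*\nu)$, and it is the identity on $\partial P$. Local sections show that $\Sigma$ is holomorphic.

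\begin{prop}[Marked Systems Form Curves]\label{Pz}
The assignment $(S',\phi)\mapsto[\phi_0]$ identifies $Z(\mu)$ with
\[ \{\xi\in T(P,v)\,|\,\pi(\xi)=\Sigma(\xi,\mu)\}. \]
At each point of this set, $d\pi-\partial_\xi\Sigma$ is surjective with a kernel of dimension $1$. So $Z(\mu)$ is a one-dimensional complex submanifold of $T(P,v)$.
\end{prop}

\pf The class $[\phi_0]$ is independent of all choices, and it satisfies the equation by (\ref{lift}). Conversely, let $[\nu]$ satisfy the equation. Then $\nu$ and $\mu+R^*\nu$ have solutions $\phi_0,\phi_1:P\to\disk$ that agree on $\partial P$. The mapping $R'=\phi_0\circ R\circ\phi_1^{-1}$ is analytic, and $\phi_1|_X$ is a matching from $S$ to $(\disk,R')$. If two elements of $Z(\mu)$ give the same class, we may use the same $\phi_0$ for both after a conformal change of coordinates. Their lifts $\phi_1$ have the same coefficient and the same boundary values. So the lifts coincide, and the marked systems do as well.

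At $(S',\phi)$, use coefficients $\beta$ on $P'$ to describe both Teichm\"uller spaces. For $T(P)$, the changes of base by $\phi_0$ and by $\phi_1$ are the same. From (\ref{lift}) we have
\[ \mu+R^*(\phi_0^*\beta)=\phi_1^*({R'}^*\beta). \]
So $\partial_\xi\Sigma$ is induced by $\beta\mapsto{R'}^*\beta$. It is the adjoint of the push-forward $R'_*:Q(P')\to Q(P'\setminus\{v'\})$, which sums over all inverse branches. The set $X'=\phi(X)$ is thick, so (\ref{lue}) gives
\[ \|R'_*q\|\le\int_{P'\setminus X'}|q|\le\kappa\|q\|,\qquad\kappa<1. \]
Let $i$ denote the isometric inclusion. The operators $i-sR'_*$, $0\le s\le1$, are bounded below. Thus they are injective and semi-Fredholm, and their index is constant \cite[Ch.~IV.5]{ka}. It is $-1$ at $s=0$. Hence the range of $i-R'_*$ is closed and of codimension $1$, and the adjoint is surjective with a one-dimensional kernel. A finite-dimensional kernel is complemented, so the Implicit Function Theorem applies. \qed

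The same lifting procedure works on all entry domains. Suppose that $c,d\in\Lambda$, and that $\psi:(P_c,c)\to(P_d,d)$ is quasi-conformal and equal to $\iota_c^d$ on $\partial P_c$. Then there is a quasi-conformal $\hat\psi:\C\to\C$ with
\begin{equation}\label{hat}
\hat\psi=\iota_c^d\ \text{ on }Y_c,\qquad
R_d\circ\hat\psi=\psi\circ R_c\ \text{ on }\C\setminus Y_c .
\end{equation}

\begin{prop}[The Curve $Z(0)$ is the Wake]\label{Pl}
The mapping $c\mapsto(S_c,\iota_c)$ is biholomorphic from $\Lambda$ onto $Z(0)$.
\end{prop}

\pf Its values are in $Z(0)$ by Lemma~\ref{Lm}. Move $\partial P$ by $\iota_c$, move $c_*$ to $c\in P_c$, and extend this holomorphic motion. This provides mappings $\phi_0$ whose coefficients are holomorphic in $c$, so our mapping is holomorphic. It remains to show that it is bijective.

If $c$ and $d$ have the same image, apply (\ref{hat}) to the conformal conjugation $\psi$. Then $\hat\psi$ is conformal on $\C$, and equal to $\Phi_d^{-1}\circ\Phi_c(z)=z+O(1/z)$ near $\infty$. Thus $\Phi_c=\Phi_d$ and $c=d$.

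Now let $(S',\phi)\in Z(0)$, and write $f=f_{c_*}$, $Y=Y_{c_*}$. Consider the coefficient that is $R^*\mu_{\phi_0}$ on all entry domains and $0$ on $Y$. Let $w_1(z)=z+O(1/z)$ be its solution on $\C$. After a conformal change of $S'$ we have $\phi_1=w_1$ on $P$. Set $w_0=\phi_0$ on $P$ and $w_0=w_1$ elsewhere; it is quasi-conformal by gluing. We have $R=f$ on $f^{-1}(P)$, $R=R\circ f$ on the other entry domains, and $f(Y)\subset Y\setminus P$. Therefore $f^*\mu_{w_0}=\mu_{w_1}$, and by the normalization
\[ w_0\circ f\circ w_1^{-1}=f_c\qquad\text{with }c=w_0(c_*)=v'. \]
Outside of $P$, $w_0$ and $w_1$ agree. So $w_1$ conjugates $f$ to $f_c$ on $\{G_{c_*}\ge1\}$, on the closed rays with angles $2^n\theta^\pm$, $n\ge0$, and near the cycle in the orbit of the vertex. On the first set it is conformal, hence equal to $\Psi_c\circ\Psi_{c_*}^{-1}$. The images of the rays avoid the critical value $c$, so this equality extends along the rays by pullback. The image of the cycle is repelling, since this is a topological property. Lemma~\ref{Lw} shows that $c\in\Lambda$, $P'=P_c$, and $\phi=\iota_c$ on $\partial P$. Thus $(S',\phi)$ and $(S_c,\iota_c)$ give the same point of $T(P,v)$, and they are equal by Prop.~\ref{Pz}. \qed

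\subsection{$h$ is Quasi-Conformal}\label{s33}
For a system $S'$, let $N'$ be the set of points where all iterates of $R'$ are defined. Call $(S',\phi')$ and $(S'',\phi'')$ \emph{hybrid-equivalent}, if $\phi''\circ(\phi')^{-1}$ extends to a quasi-conformal conjugation $\psi$ with $\dbar\psi=0$ a.e.~on $N'$. This is an equivalence relation. For $S'=S_c$, the sets $N'$ and $\K_c\cap P_c$ differ by preimages of $X_c\cap\K_c$, which form a null set.

\begin{lem}[Hybrid Classes are Graphs]\label{Lh}
Each hybrid class meets each $Z(\mu)$ in exactly one point. This point of $T(P,v)$ depends holomorphically on $\mu\in B(X)$.
\end{lem}

\pf Fix $(S',\phi)$. The domain $P'$ is the disjoint union of $N'$ and the sets $(R')^{-n}(X'\cap P')$, $n\ge0$. If $\psi$ is a hybrid-equivalence to an element of $Z(\mu)$, its coefficient $\beta$ is determined: it is $(\phi^{-1})^*\mu$ on $X'$, it is the pullback of this on the preimages of $X'$, and it is $0$ on $N'$. This proves uniqueness. Conversely, these rules define an $R'$-invariant $\beta\in B(P')$ that is holomorphic in $\mu$. Conjugating $S'$ by a solution $\psi$ gives a system, which is marked by $\psi\circ\phi$. It belongs to $Z(\mu)$, and its class in $T(P,v)$ is $[\phi_0^*\beta]$. \qed

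Now let $\eta$ be a matching as in Thm.~\ref{Th}, and set $\mu=\mu_\eta$. The mapping $(S',\phi)\mapsto(S',\phi\circ\eta)$ is a bijection $\tilde Z(0)\to Z(\mu)$. It is the restriction of the change of base by $\eta_0$, so it is biholomorphic. By Prop.~\ref{Pl} we have conformal identifications
\[ \Lambda\cong Z(0),\qquad\tilde\Lambda\cong Z(\mu). \]
Item~1 of Thm.~\ref{Th} follows from Lemma~\ref{Lh}, and $h$ is the bijection $Z(0)\to Z(\mu)$ along hybrid classes.

Choose $k$ with $\|\mu\|_\infty<k<1$. By Prop.~\ref{Pz}, the set
\[ \mathcal Z=\{(\xi,t)\,|\,|t|<1/k,\ \xi\in Z(t\mu)\} \]
is a two-dimensional complex submanifold of $T(P,v)\times\C$, and $t$ is a submersion on it. By Lemma~\ref{Lh}, $\mathcal Z$ is a disjoint union of \emph{leaves}, which are graphs of holomorphic functions $\xi(t)$ on $|t|<1/k$. These functions are locally equicontinuous by Cauchy's estimate, since $T(P,v)$ is bounded. Following the leaves gives bijections $h_t:Z(0)\to Z(t\mu)$ with $h_0=\id$ and $h_1=h$.

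Around any $(\xi_0,t_0)\in\mathcal Z$, choose a chart of the form $(w,t)$. By equicontinuity there are an $\varepsilon>0$ and a neighborhood $O$ of $\xi_0$ in $Z(t_0\mu)$, such that the leaves through $O$ stay in the chart for $|t-t_0|<\varepsilon$. Their $w$-coordinates form a holomorphic motion of an open subset of $\C$. So $h_t\circ h_{t_0}^{-1}$ is a quasi-conformal embedding of $O$, and its coefficient is holomorphic in $t$. A compact path in a leaf is covered by finitely many of these disks $|t-t_0|<\varepsilon$. Hence every $h_t$ is a locally quasi-conformal homeomorphism.

Let $A\subset\Lambda$ be compact. Cover $h_{t_0}(A)$ with finitely many sets $O$ and apply the chain rule. This shows that $t\mapsto\mu_{h_t}|_A$ is holomorphic from the disk $|t|<1/k$ to $B(A)$. It vanishes at $t=0$, so the Schwarz Lemma gives $\|\mu_h|_A\|_\infty\le k$. Since $A$ and $k$ are arbitrary, $h$ is $K(\eta)$-quasi-conformal.

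\subsection{Further Properties of $h$}\label{s34}
We complete the proof of Thm.~\ref{Th}. By item~2 of Lemma~\ref{Lm}, $\psi_c$ maps $X_c\cap\K_c$ onto $\tilde X_d\cap\K_d$. A point of $P_c$ escapes, iff some iterate of $R_c$ takes it to $X_c\setminus\K_c$. So $\psi_c$ respects the filled Julia sets. It maps the critical value $c$ to $d$, thus $c\in\M$ iff $d\in\M$.

If $c=\Psi_M(x,y)$ with $(x,y)\in\X\cap\Pi$, then $c=\Psi_c(x,y)\in X_c$, and $d=\psi_c(c)$ becomes
\begin{equation}\label{ext}
h=(\Psi_M\circ\Psi_{\tilde c_*}^{-1})\circ\eta\circ(\Psi_{c_*}\circ\Psi_M^{-1})
\qquad\text{on }\Psi_M(\X\cap\Pi).
\end{equation}
The outer factors are conformal, and $\Psi_{c_*}(\X\cap\Pi)$ has full measure in $X_{c_*}$. So the dilatation of $h$ is at least $K(\eta)$, which proves item~2. Formula (\ref{ext}) holds in $\Lambda$ near every point of $\partial\Lambda\setminus\{a\}$. Under the assumptions of item~4 it gives $h=\id$ on $\partial\Lambda$, and item~4 follows by gluing.

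Suppose that $c$ is in a hyperbolic component. The Fatou component containing $c$ is periodic and lies in $P_c$, and $\psi_c$ is conformal in the interior of $\K_c$. So $f_d$ has an attracting cycle with the same multiplier. The multiplier is a conformal coordinate, thus $h$ is analytic at $c$.

Suppose that $c_0$ is in a non-hyperbolic component of the interior of $\M$, and set $d_0=h(c_0)$. For $c$ near $c_0$ there are quasi-conformal conjugations $\tau_c$ from $f_{c_0}$ to $f_c$ that extend $\Phi_c^{-1}\circ\Phi_{c_0}$, with coefficients holomorphic in $c$ \cite{mss}. Push these coefficients to $\tilde P_{d_0}$ by $\psi_{c_0}$, and pull them back to all entry domains by $\tilde R_{d_0}$. The result is $f_{d_0}$-invariant and supported on $\K_{d_0}$. Its normalized solution $\tilde\tau_c$ conjugates $f_{d_0}$ to $f_{d(c)}$, where $d(c)$ is holomorphic. The mapping $\tilde\tau_c\circ\psi_{c_0}\circ\tau_c^{-1}$ has the properties of item~1, so $h(c)=d(c)$. This proves item~3. \qed

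Under the assumptions of item~4, $h$ is a surgery in the usual sense. Apply (\ref{lift}) to the matching $\iota_c\circ\eta\circ\iota_c^{-1}$ with $\phi_0=\id$, and extend the lift by the identity. We obtain a quasi-conformal $\eta_c:\C\to\C$ that permutes the return domains conformally, with $R_c\circ\eta_c=R_c$.

\begin{prop}[Global Conjugation]\label{Pg}
In this situation, $f_c\circ\eta_c$ is conjugate to $f_{h(c)}$ by a quasi-conformal homeomorphism $\chi$ of $\C$, with $\chi(\K_c)=\K_{h(c)}$ and $\dbar\chi=0$ a.e.~on $\K_c$.
\end{prop}

\pf Set $d=h(c)$ and $\chi=\hat\psi_c\circ\eta_c$, with $\hat\psi_c$ from (\ref{hat}). Outside of $P_c$ we have $\chi=\hat\psi_c$. On $P_c$ we have $\chi=\psi_c$, because both are lifts of $\psi_c$ and they agree on $X_c$. Now $f_d\circ\hat\psi_c=\chi\circ f_c$ holds on $Y_c$ and on $f_c^{-1}(P_c)$ by (\ref{hat}). On each other entry domain, both sides are lifts of $\psi_c$ with the same boundary values, so it holds there too. Composing with $\eta_c$ gives $f_d\circ\chi=\chi\circ f_c\circ\eta_c$. The remaining properties are inherited from $\psi_c$ and $\iota_c^d$. \qed

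\section{Combinatorial Constructions}\label{s4}
\subsection{Matchings from Mappings of Angles}\label{s41}
The symbol $\asymp$ means equality up to a bounded factor. An increasing homeomorphism $e$ between compact intervals is \emph{tame}, if it is quasi-symmetric and $|e(x)-e(p)|\asymp|x-p|$ for both endpoints $p$. A finite concatenation of tame mappings is tame: two short adjacent intervals of length $\ell$, whose union contains a junction, both have images of length $\asymp\ell$. In particular, piecewise linear homeomorphisms are tame.

Let $A\subset\overline I$ be a closed interval with rational endpoints in $C$, such that no gap in $A$ has an endpoint in $\partial A$. If $N$ is a common denominator of $\theta^\pm$ and of the endpoints of $A$, then a gap of time $n$ has its endpoints in $2^{-n}N^{-1}\Z$. So there is a $\delta\in(0,1)$, such that distinct gaps $J,J'\subset A$ satisfy
\begin{equation}\label{sep}
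\dist(J,J')\ge\delta\min(|J|,|J'|),\qquad\dist(J,\partial A)\ge\delta|J| .
\end{equation}

\begin{prop}[Combinatorial Criterion]\label{Pe}
Let $c_*\in\Lambda$ be a center. Suppose that $e:\overline I\to\overline I$ is tame, preserves $C$, and is affine on every gap, and that for $x,x'\in C$
\[ \gamma_{c_*}(x)=\gamma_{c_*}(x')\iff\gamma_{c_*}(e(x))=\gamma_{c_*}(e(x')). \]
Then there is a matching $\eta:X_{c_*}\to X_{c_*}$ with $\eta=\id$ on $\partial P_{c_*}$, which is given on the sides of each box $\Pi_J$ by the similarity $\Pi_J\to\Pi_{e(J)}$ extending $e$. If $e$ is piecewise linear and fixes finitely many given rational points of $C$, then $\eta$ can be chosen as the identity on the corresponding rays.
\end{prop}

\pf Cut $\overline I$ at the given points, if there are any. If one of them is an endpoint of a gap, then $e=\id$ on this gap; cut at its other endpoint too, and use the identity above it. Each remaining piece $A$ satisfies (\ref{sep}), and $e:A\to A$ is tame.

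Define a mapping $b$ on the boundary of the rectangle $A\times[0,1]$. On each gap $J$ it runs through the three upper sides of $\Pi_J$ at constant speed, and elsewhere it is the identity. The boxes are similar, so $b$ is Lipschitz, and it is uniformly bi-Lipschitz on each gap. For $u$ in a gap, $|b(u)-u|$ is bounded by a multiple of the height of $b(u)$.

To show that $b$ is bi-Lipschitz, take $u\in J$ and $u'\notin J$. If $u'$ lies in a gap $J'$, we may assume $|J'|\le|J|$. Set $\Delta=|b(u)-b(u')|$. It suffices to see that $b$ moves both points by $O(\Delta)$. If $u'$ is on one of the three upper sides of the rectangle, then $|J|=O(\Delta)$ by (\ref{sep}). Otherwise the height of $b(u')$ is either $0$, or it is $O(|J'|)=O(\Delta)$ by (\ref{sep}). Then the height of $b(u)$ is $O(\Delta)$ as well.

So the image of $b$ is a quasi-circle, which bounds the part of $\X$ above $A$. Extend $e$ by the identity to the boundary of the rectangle. It is quasi-symmetric by tameness, so $b\circ e\circ b^{-1}$ extends quasi-conformally to the inside of the quasi-circle. Together these extensions form a homeomorphism of $\X$ with the required boundary values.

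The mapping $\Psi_{c_*}:\X\to X_{c_*}$ identifies only points of $C$, so by assumption our homeomorphism descends to a homeomorphism $\eta$ of $X_{c_*}$. Two gaps belong to the same return domain, iff their endpoints have the same landing points. Thus $\eta$ permutes the curves $\partial D$, and $R\circ\eta=R$ holds on them. On $\partial D$, $\eta$ therefore agrees with one of the two conformal mappings $\omega:D\to D'$ satisfying $R\circ\omega=R$. Extend $\eta$ by these mappings, and by the identity outside of $P_{c_*}$. The diameters of the return domains tend to $0$, since $\Psi_{c_*}$ is uniformly continuous on $\X$. So the extension is a homeomorphism of $\C$. It is quasi-conformal off $\partial\K_{c_*}$, and by removability it is quasi-conformal everywhere. \qed

\subsection{Homeomorphisms on Strips}\label{s42}
We recall the setting of \cite[Sect.~3.1]{ju}. There are preperiodic angles
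\[ \Theta_1^-<\dots<\Theta_4^-<\Theta_4^+<\dots<\Theta_1^+, \]
none of which returns to $I=(\Theta_1^-,\Theta_1^+)$. The parameter rays with the angles $\Theta_1^\pm$ and $\Theta_4^\pm$ land in pairs and bound $\strip_M$. For $c\in\E_M=\strip_M\cap\M$, the eight dynamic rays land in four pairs. Let $\E_c$ be the part of $\K_c$ in the closed strip between the first and fourth pair. This strip is cut into $V_c,W_c$ by the second pair, and into $\tilde V_c,\tilde W_c$ by the third.

The surgery uses a mapping $\zeta_c$ that is conformal $V_c\to\tilde V_c$ and $W_c\to\tilde W_c$, respects the order of the vertices, and is the identity outside of the strip. On $V_c$ it satisfies $f_c^{\tilde k}\circ\zeta_c=f_c^k$, where $k,\tilde k\ge1$ are the first times at which the images of $V_c,\tilde V_c$ meet $\E_c$. The same holds for $W_c$. The mapping $\zeta_c$ defines a homeomorphism of $\K_c$. Jung's homeomorphism, which we call $h_J$ here, fixes both vertices of $\E_M$. For $d'=h_J(c)$ there is a quasi-conformal homeomorphism of $\C$, conformal a.e.~on $\K_c$, that conjugates $f_c\circ\zeta_c$ on $\K_c$ to $f_{d'}$ on $\K_{d'}$.

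\medskip\noindent\textbf{Proof of Thm.~\ref{Tj}:} Take $\theta^\pm=\Theta_1^\pm$, so $\E_M\setminus\{a\}\subset\Lambda$, and choose a center $c_*\in\E_M$. For $j\ge1$, the boundary of $f_c^j(V_c)$ avoids the open sector between $\ray_c(\theta^\pm)$. So $f_c^j(V_c)$ contains this sector or is disjoint from it. For $j<k$ it must be disjoint, and likewise for the other three strips. Hence $\zeta_c$ permutes the return domains, and $R_c\circ\zeta_c=R_c$.

In the coordinates $(x,y)$, $\zeta_c$ is given piecewise by similarities. It acts on the angles by a piecewise linear homeomorphism $e$ of $\overline I$, which permutes the gaps affinely and fixes $\Theta_4^\pm$. Since $\zeta_{c_*}\circ\gamma_{c_*}=\gamma_{c_*}\circ e$, Prop.~\ref{Pe} yields a matching $\eta$ that is the identity on the rays $\Theta_4^\pm$. Let $h\in\G_{qc}$ be given by Thm.~\ref{Th}.

Fix $c\in\E_M\setminus\{a\}$. On each return domain, $\eta_c$ and $\zeta_c$ are conformal with the same boundary values. So they agree there, and on all of $\K_c$ by continuity. Set $d=h(c)$ and $d'=h_J(c)$. With Prop.~\ref{Pg} we obtain a quasi-conformal $\phi:\C\to\C$, conformal a.e.~on $\K_d$, that conjugates $f_d$ on $\K_d$ to $f_{d'}$ on $\K_{d'}$.

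Let $H$ be the circle homeomorphism given by the boundary values of $\Phi_{d'}\circ\phi\circ\Phi_d^{-1}$. By Lindel\"of's Theorem, $\ray_d(x)$ lands at $z$, iff $\ray_{d'}(H(x))$ lands at $\phi(z)$. The point $\beta=\gamma_d(0)$ is the only fixed point where exactly one ray lands, so $H(0)=0$. The rays landing in $f_d^{-n}(\beta)$ have the angles $2^{-n}\Z/\Z$. So $H$ preserves each of these sets, and $H=\id$. Consequently $\phi$ and $\Phi_{d'}^{-1}\circ\Phi_d$ have bounded hyperbolic distance in $\widehat\C\setminus\K_{d'}$. As in \cite{dh}, the latter mapping combines with $\phi|_{\K_d}$ to a homeomorphism. It is conformal by Rickman's Lemma, thus $d=d'$.

We have shown that $h=h_J$ on $\E_M$. By (\ref{ext}), $h$ is the identity on $\partial\strip_M$, so we may redefine it as the identity outside of $\strip_M$. Quasi-conformal mappings are locally H\"older continuous. Finally, Jung's extension is a homeomorphism that agrees with $h$ on $\E_M$ and is quasi-conformal off $\E_M$. It is quasi-conformal by Rickman's Lemma. \qed

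\subsection{Real Wakes}\label{s43}
If $\theta\in(0,1/2)$ is rational and its orbit avoids $(\theta,1-\theta)$, then $\ray_M(\theta)$ and $\ray_M(1-\theta)$ land together on the real axis. Conversely, the root angles of a real hyperbolic component of period $>1$ are of this form; see \cite{za}. Call a rational $\theta\in(0,1/2)$ \emph{admissible}, if $2^n\theta\notin[\theta,1-\theta]$ for all $n\ge1$. It is strictly preperiodic, and it defines a wake with $I=(\theta,1-\theta)$. Fix such a wake. The interval $A_0=[\theta,1/2]$ satisfies (\ref{sep}), since the orbit of $1/2$ does not return to $\overline I$.

The next lemma is a variant of the quasi-symmetric uniformization of Cantor sets \cite{dse}, with the additional requirement that the mapping is affine on the gaps. Cf.~\cite{lmm} for a related flexibility of Julia sets.

\begin{lem}[Moving the Gaps]\label{Lg}
Given gaps $J_1<\dots<J_m$ and $J_1'<\dots<J_m'$ in $A_0$, there is a tame $e:A_0\to A_0$ that permutes the gaps affinely and satisfies $e(J_i)=J_i'$.
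\end{lem}

\pf A \emph{bridge} is a closed interval $A\subset A_0$ with distinct endpoints in $C$, such that $\dist(J,\partial A)\ge\delta|J|$ for all gaps $J\subset A$. If $n$ is minimal with $2^{1-n}\le|A|$, then $A$ contains an $n$-th preimage of $I$. So a largest gap of $A$ has length at least $|I||A|/4$. Removing such a gap will be called \emph{splitting}. By (\ref{sep}) it leaves two bridges, with lengths between $\rho|A|$ and $\lambda|A|$, where $\rho=\delta|I|/4$ and $\lambda=1-\rho$.

Any given gap appears after finitely many splittings of $A_0$. By further splittings we obtain two finite decompositions of $A_0$ into equally many bridges and gaps, with $J_i$ and $J_i'$ at the same positions. So it is enough to find a tame mapping between any two bridges $A$ and $A'$ that matches their gaps affinely.

Split $A$, and keep splitting the rightmost bridge. Let $r_1>r_2>\dots$ be the lengths of the successive rightmost bridges. Splitting the $i$-th one leaves a bridge $B_i$ on the left, with $|B_i|\asymp r_i$. The integers $k_i=\lfloor\log(r_i/r_1)/\log\lambda\rfloor$ increase strictly, with bounded increments. Split $B_i$ into $k_{i+1}-k_i$ bridges. Proceed in the same way at the left end of $A$. Now the interior of $A$ is a two-sided alternating sequence of gaps $L_k$ and bridges $A_{(k)}$, $k\in\Z$, with
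\begin{equation}\label{whit}
|L_k|\asymp|A_{(k)}|\asymp\dist(A_{(k)},\partial A)\asymp\lambda^{|k|}|A| .
\end{equation}
The constants depend only on $\rho$. Call the $A_{(k)}$ the \emph{children} of $A$. Repeat the construction in every child, and do the same in $A'$. Lengths are multiplied by at most $\lambda$ in each generation, so every gap gets a finite address. Map gaps with equal addresses affinely to each other. This increasing bijection between dense sets extends to a homeomorphism $e:A\to A'$.

For an interval $B$ set $\sigma(B)=|e(B)|/|B|$. By (\ref{whit}), $\sigma$ changes by a bounded factor from a descendant $B$ of $A$ to any of its children or gaps $L_k$. We claim that
\begin{equation}\label{sig}
\sigma(U)\asymp\sigma(B),\quad\text{if the interval $U\subset B$ is not contained in a child of $B$.}
\end{equation}
If $U$ contains an endpoint of $B$, this follows from (\ref{whit}) by summing geometric series. In general, $U$ is made up of subintervals of the gaps $L_k$, and of subintervals of children that contain an endpoint of that child. The first case applies to the latter pieces, which proves (\ref{sig}). Taking $B=A$ gives the condition at the endpoints.

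Let $U,V$ be adjacent intervals of equal length, and let $B$ be the smallest descendant containing both. Suppose that $U$ lies in a child $B_2$ of a child $B_1$ of $B$. Since $V\not\subset B_1$, we have $\dist(B_2,\partial B_1)\le|U|$, thus $|B_2|=O(|U|)$ by (\ref{whit}). So in any case, the smallest descendant containing $U$ is a bounded number of generations below $B$. Now (\ref{sig}) gives $\sigma(U)\asymp\sigma(B)$, and likewise for $V$. Thus $e$ is quasi-symmetric. \qed

A real hyperbolic component \emph{belongs to} a gap $J\subset A_0$, if its smaller root angle lies in $J$ and its period is the time $n$ of $J$. There is at most one such component, because $x\mapsto2^nx$ has only one fixed point in $J$.

\begin{prop}[Moving Components in a Real Wake]\label{Pr}
Suppose that $\Omega_i$ belongs to $J_i$ and $\Omega_i'$ belongs to $J_i'$, with gaps as in Lemma~\ref{Lg}. There is an $h\in\G_{qc}$ with $h(\Omega_i)=\Omega_i'$ for all $i$, which is the identity outside of $\Lambda$.
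\end{prop}

\pf Let $c_*$ be the center of $\Omega_1$, and write $\gamma=\gamma_{c_*}$. We claim that for $x,x'\in C$,
\begin{equation}\label{real}
\gamma(x)=\gamma(x')\iff x'\in\{x,1-x\}.
\end{equation}
The vertex $z_*$ is real, and the sector meets $\R$ in $(-\infty,z_*)\ni c_*$. So real points outside of the sector have real preimages. By induction along the orbit, the endpoints of gaps have real landing points. These endpoints are dense in $C$, thus $\gamma(C)\subset\R$ and $\gamma(1-x)=\gamma(x)$. For the converse, denote by $\|x\|$ the distance from $x$ to $\Z$. For $x\in C$ and $n\ge0$, the point $\gamma(2^nx)\in Y_{c_*}$ is real and not $0$. By symmetry with respect to the imaginary axis, it is positive iff $\|2^nx\|<1/4$. So $\gamma(x)$ determines the itinerary of $\|x\|$ under the expanding tent map $u\mapsto\|2u\|$, and this determines $\|x\|$.

Take $e$ from Lemma~\ref{Lg}, and extend it by $e(1-x)=1-e(x)$. By (\ref{real}), Prop.~\ref{Pe} applies, and Thm.~\ref{Th} yields $h\in\G_{qc}$. The return domains correspond to the pairs of gaps $J$, $1-J$. Their boundaries contain no periodic points, and no interior points of the filled Julia set.

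Let $c$ be the center of $\Omega_i$. The dynamic ray with its root angle lands at a periodic point on the boundary of the Fatou component of $c$. So this Fatou component lies in the return domain of $J_i$, and $R_c(c)=c$. Then $d=h(c)=\psi_c(c)$ lies in the return domain of $J_i'$, and $R_d(d)=d$. Thus $d$ is a center whose period is the time $n'$ of $J_i'$. By the same argument in reverse, its root angles lie in $J_i'\cup(1-J_i')$. Each of these two intervals contains only one fixed point of $x\mapsto2^{n'}x$, so $d$ is the center of $\Omega_i'$. \qed

\section{Groups of Homeomorphisms of $\M$}\label{s5}
To apply Prop.~\ref{Pr} to an arbitrary window, we need a wake that begins just before it.

\begin{lem}[Wakes Before a Window]\label{La}
The smaller root angle $\vartheta$ of a window is a limit of admissible angles $\theta<\vartheta$. When $\theta$ is close to $\vartheta$, the window belongs to a gap of the corresponding wake.
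\end{lem}

\pf Let $n$ be the period and $I_0=(\vartheta,1-\vartheta)$. Since the component is primitive, its two root angles have disjoint orbits \cite{mi}. Thus $2^j\vartheta\notin\overline{I_0}$ for $0<j<n$, which implies the second statement. Set $\tau(u)=\vartheta-2^{-n}(\vartheta-u)$. Choose $U=(\vartheta-\varepsilon,\vartheta)$ so small that $2^j\tau(\overline U)$ avoids $\overline{I_0}$ for $0<j<n$.

The angles whose orbits meet $I_0$ form a dense union of open intervals, each mapped affinely onto $I_0$ at its first entry. None of these has the right endpoint $\vartheta$, since $\vartheta$ is not mapped to $1-\vartheta$. So one of them has its left endpoint $x$ in $U$. For some $l\ge1$ we have $2^lx=\vartheta$, and $2^jx\notin\overline{I_0}$ for $0\le j<l$. Set $\tau'(u)=x-2^{-l}(\vartheta-u)$. For large $N$, the fixed point $y$ of $\tau'\circ\tau^N$ is close to $x$. It is a periodic angle in $U$ whose orbit avoids $\overline{I_0}$.

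Fix $y$, and consider $\theta=\tau^m(y)$ for $m\to\infty$. Its forward orbit consists of the angles $\tau^i(y)<\theta$, $0\le i<m$, and of angles whose distance from $I_0$ is bounded below independently of $m$. So $\theta$ is admissible for large $m$, and $\theta\to\vartheta$. \qed

\noindent\textbf{Proof of Thm.~\ref{Tw}:} 1. The order from right to left is the order of increasing root angles in $(0,1/2)$. For $n\ge3$, let $\Delta_n$ be the component with the root angle $\vartheta_n=(2^{n-1}-1)/(2^n-1)$. These angles increase to $1/2$, and
\[ \|2^j\vartheta_n\|=2^{j-1}/(2^n-1)<1/3\qquad\text{for }0<j<n. \]
So $\Delta_n$ is real. An admissible $\theta$ satisfies $\|2\theta\|<\theta$, thus $\theta>1/3$. Hence $\Delta_n$ belongs to a gap for every admissible $\theta<\vartheta_n$.

We show by descending induction on $i$: for every sufficiently large $n$, some element of $\G_{qc}$ preserves $\Omega_j$ for $j<i$ and maps $\Omega_j$ to $\Delta_{n+j}$ for $j\ge i$. For $i=m+1$ take the identity. Suppose that the statement holds for $i+1$, and fix a large $n$. By Lemma~\ref{La} there is a wake that does not contain $\Omega_1,\dots,\Omega_{i-1}$, and in which $\Omega_i$ belongs to a gap. For every large $n'$, Prop.~\ref{Pr} sends $\Omega_i,\Delta_{n+i+1},\dots,\Delta_{n+m}$ to $\Delta_{n'+i},\dots,\Delta_{n'+m}$. Composition completes the induction. With $i=1$, both given lists are mapped to the same list, which proves item~1.

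2. In each of the groups $\G_a$, $\G_b$, $\G_q$, the elements that map a given hyperbolic component $\Omega$ to a given component $\Omega'$ form an open set \cite[Prop.~5.2]{ju}. Every element of $\G_{qc}$ defines an element of these groups, so for two windows this set is non-empty by item~1. It remains to find two windows that are not related by any composition of Jung's homeomorphisms and their inverses.

Say that a center $c$ has the \emph{separation property}, if for every cut point $z\in\partial\K_c$ of $\K_c$, any two bounded Fatou components are separated in $\K_c$ by some point in the grand orbit of $z$. This property is invariant under Jung's homeomorphisms. Indeed, in the notation of Sect.~\ref{s42}, set $g=f_c\circ\zeta_c$ on $\K_c$. For $z\in\overline{V_c}\cap\K_c$ we have
\[ g^{\tilde k}(z)=f_c^{\tilde k-1}(g(z))=f_c^k(z)=g^{k-1}(f_c(z)), \]
because the intermediate points are outside of the open sector. The same holds on $\overline{W_c}$, and elsewhere $g=f_c$. So $g$ and $f_c$ have the same grand orbits in $\K_c$. The conjugation from $g$ to $f_{h_J(c)}$ is the restriction of a homeomorphism of $\C$, thus it preserves all notions in the definition.

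The real center $c$ of period $3$ has the separation property. A cut point $z\in\partial\K_c$ has at least two external angles, and after some doublings their first binary digits differ. So an iterate of $z$ lies on the spine $(-\beta,\beta)\subset\R$, and a later iterate lies in the Hubbard tree $T=[c,f_c(c)]$. Now consider the regulated arc \cite{ors} joining the centers of two bounded Fatou components. Iterate it, and keep only one half whenever it contains $0$ in its interior. Eventually both endpoints are in the critical cycle, and the arc contains $[c,0]$ or $[0,f_c(c)]$. After at most two more steps it covers $T$. So the original arc contains a point in the grand orbit of $z$. This point belongs to the Julia set, thus it separates the two components.

Let $c'=c\ast c$ be obtained by tuning $c$ with itself. It is the center of a window of period $9$. The mapping $f_{c'}$ permutes three disjoint real intervals cyclically, so these avoid the grand orbit of the fixed point $\alpha$, which is a cut point. One of the intervals joins $0$ to $f_{c'}^3(0)$, and these two points lie in different Fatou components. So $c'$ does not have the separation property, and the windows of $c$ and $c'$ are as required. \qed

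\begin{thebibliography}{99}\small
\bibitem{br} L.~Bers, H.~L.~Royden, Holomorphic families of injections, Acta Math.~{\bf157}, 259--286 (1986).
\bibitem{bd} B.~Branner, A.~Douady, Surgery on complex polynomials, in: \emph{Holomorphic dynamics}, LNM~{\bf1345}, 11--72 (1988).
\bibitem{bf1} B.~Branner, N.~Fagella, Homeomorphisms between limbs of the Mandelbrot set, J.~Geom.~Anal.~{\bf9}, 327--390 (1999).
\bibitem{bf2} B.~Branner, N.~Fagella, Extensions of homeomorphisms between limbs of the Mandelbrot set, Conform.~Geom.~Dyn.~{\bf5}, 100--139 (2001).
\bibitem{cg} L.~Carleson, T.~W.~Gamelin, \emph{Complex Dynamics}, Springer 1993.
\bibitem{dse} G.~David, S.~Semmes, \emph{Fractured Fractals and Broken Dreams}, Oxford University Press 1997.
\bibitem{ors} A.~Douady, J.~H.~Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ.~Math.~Orsay 1984--85.
\bibitem{dh} A.~Douady, J.~H.~Hubbard, On the dynamics of polynomial-like mappings, Ann.~Sci.~\'Ecole Norm.~Sup.~{\bf18}, 287--343 (1985).
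\bibitem{dht} A.~Douady, J.~H.~Hubbard, A proof of Thurston's topological characterization of rational functions, Acta Math.~{\bf171}, 263--297 (1993).
\bibitem{ds} D.~Dudko, D.~Schleicher, Homeomorphisms between limbs of the Mandelbrot set, arXiv:1008.5355.
\bibitem{ep} A.~Epstein, \emph{Transversality in holomorphic dynamics}, manuscript.
\bibitem{gl} F.~P.~Gardiner, N.~Lakic, \emph{Quasiconformal Teichm\"uller Theory}, AMS 2000.
\bibitem{js} P.~W.~Jones, S.~K.~Smirnov, Removability theorems for Sobolev functions and quasiconformal maps, Ark.~Mat.~{\bf38}, 263--279 (2000).
\bibitem{ju} W.~Jung, Homeomorphisms of the Mandelbrot set, in: \emph{Dynamics on the Riemann Sphere}, EMS 2006. Numbering as in arXiv:math/0312279.
\bibitem{ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, Springer 1966.
\bibitem{lv} O.~Lehto, K.~I.~Virtanen, \emph{Quasiconformal Mappings in the Plane}, Springer 1973.
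\bibitem{lp1} L.~Lomonaco, C.~L.~Petersen, On quasi-conformal (in-)compatibility of satellite copies of the Mandelbrot set: I, arXiv:1505.05422.
\bibitem{lp2} L.~Lomonaco, C.~L.~Petersen, On qc compatibility of satellite copies of the Mandelbrot set: II, arXiv:2504.16195.
\bibitem{lue} D.~H.~Luecking, Inequalities on Bergman spaces, Illinois J.~Math.~{\bf25}, 1--11 (1981).
\bibitem{luo} Y.~Luo, On the inhomogeneity of the Mandelbrot set, arXiv:1808.10408.
\bibitem{lmm} Y.~Luo, M.~Mj, S.~Mukherjee, Universality of the Basilica, arXiv:2601.13553.
\bibitem{ly1} M.~Lyubich, Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture, Ann.~of Math.~{\bf149}, 319--420 (1999).
\bibitem{ly2} M.~Lyubich, Dynamics of quadratic polynomials, III: Parapuzzle and SBR measures, Ast\'erisque {\bf261}, 173--200 (2000).
\bibitem{mss} R.~Ma\~n\'e, P.~Sad, D.~Sullivan, On the dynamics of rational maps, Ann.~Sci.~\'Ecole Norm.~Sup.~{\bf16}, 193--217 (1983).
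\bibitem{mi} J.~Milnor, Periodic orbits, external rays and the Mandelbrot set, Ast\'erisque {\bf261}, 277--333 (2000).
\bibitem{ri} S.~Rickman, Removability theorems for quasiconformal mappings, Ann.~Acad.~Sci.~Fenn.~Ser.~A~I {\bf449} (1969).
\bibitem{sch} D.~Schleicher, Rational parameter rays of the Mandelbrot set, Ast\'erisque {\bf261}, 405--443 (2000).
\bibitem{sl} Z.~S{\l}odkowski, Holomorphic motions and polynomial hulls, Proc.~AMS {\bf111}, 347--355 (1991).
\bibitem{za} S.~Zakeri, External rays and the real slice of the Mandelbrot set, Ergodic Theory Dynam.~Systems {\bf23}, 637--660 (2003).
\end{thebibliography}
\end{document}
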